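\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\An}{\operatorname{An}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\noindent{\it Proof. }}
\newcommand{\ep}[1]{\begin{flushright}$\square$\:[#1]\end{flushright}}
\theoremstyle{plain}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
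\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{Lyapunov spectra that Anosov diffeomorphisms can have}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C40; 37D20; 37D25}

\begin{abstract}
We find all the Lyapunov spectra of volume preserving Anosov diffeomorphisms in each homotopy class of $\T^3$. A simple spectrum with the right signs occurs if and only if it satisfies the entropy inequality. Exactly one non-simple spectrum occurs, and its double exponent is the middle exponent of the linear part. This solves the strong flexibility problem of Bochi, A.~Katok and F.~Rodriguez Hertz in dimension three.\par\vspace{.3em}
Their weak flexibility conjecture for Anosov diffeomorphisms is false in every dimension $d\ge3$. For $d\ge5$, no exponent can have multiplicity $d-1$.
\end{abstract}
\maketitle

\section{Introduction}

A $C^2$ Anosov diffeomorphism $f$ of $\T^d$ that preserves the volume $m$ is ergodic. Its {\bf Lyapunov spectrum} is the list $\lambda_1(f)\ge\dots\ge\lambda_d(f)$ of its Lyapunov exponents with respect to $m$. The spectrum is {\bf simple} if no entry is repeated.

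The map $f$ is conjugate to its {\bf linear part} $A\in\GL(d,\Z)$. If $u$ is the unstable dimension, Pesin's formula and the variational principle give the {\bf entropy inequality}
\begin{equation}\label{entropy.inequality}
\sum_{i\le u}\lambda_i(f)=h_m(f)\le h_{top}(A)=\sum_{i\le u}\lambda_i(A).
\end{equation}
Is there any other restriction? Bochi, A.~Katok and F.~Rodriguez Hertz made this the main question of their flexibility program for Anosov maps.

\begin{question}[Strong flexibility, {\cite[Problem 1.3]{BKR}}]\label{main.question}
Let $A\in\GL(d,\Z)$ be hyperbolic, with unstable dimension $u$. Let $\xi_1\ge\dots\ge\xi_u>0>\xi_{u+1}\ge\dots\ge\xi_d$ have zero sum, with $\xi_1+\dots+\xi_u\le h_{top}(A)$. Is this list the spectrum of a volume preserving Anosov diffeomorphism homotopic to $A$?
\end{question}

They expected a positive answer when the homotopy class is left free.

\begin{conjecture}[Weak flexibility, {\cite[Conjecture 1.4]{BKR}}]\label{conj.weak}
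Every list of nonzero numbers $\xi_1\ge\dots\ge\xi_d$ with zero sum is the spectrum of a volume preserving Anosov diffeomorphism of $\T^d$.
\end{conjecture}

Both statements hold for $d=2$. The conjecture is proved for simple spectra in \cite{BKR}. That paper also answers Question \ref{main.question} positively when $A$ and $\xi$ have simple spectra and all the proper partial sums of $\xi$ are smaller than those of $A$. Hu--Jiang--Jiang \cite{HJJ} made the entropy arbitrarily small, and Carrasco--Saghin \cite{CS} found examples with $\lambda_1(f)>\lambda_1(A)$. On the rigid side, Saghin--Yang \cite{SY}, Gogolev--Kalinin--Sadovskaya \cite{GKS} and Micena--Moore--J.~Rodriguez Hertz--Ures \cite{MMRU} obtain smooth conjugacies after assuming that $f$ and $A$ have the same exponents. We know of no earlier restriction on the spectrum of a general Anosov map besides \eqref{entropy.inequality}.

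\begin{notation}
Throughout, $d\ge3$ and $A\in\GL(d,\Z)$ is hyperbolic, with exactly one eigenvalue inside the unit circle. $\An^r(A)$ is the set of $C^r$ volume preserving Anosov diffeomorphisms of $\T^d$ homotopic to $A$.
\end{notation}

For $d=3$ this covers all hyperbolic matrices, up to taking inverses.

\begin{maintheo}[The spectra on $\T^3$]
Let $d=3$, and let $\xi_1\ge\xi_2>0>\xi_3$ have zero sum. This list is the spectrum of some $f\in\An^2(A)$ if and only if one of the following holds:
\begin{enumerate}
\item $\xi_1>\xi_2$ and $\xi_1+\xi_2\le h_{top}(A)$;
\item $\xi_1=\xi_2=\lambda_2(A)$.
\end{enumerate}
In both cases $f$ can be taken $C^\infty$.
\end{maintheo}

\subsection*{Organization of the paper}
Theorem \ref{thmA} (Section \ref{section.rigidity}) says when all the positive exponents can coincide, in any dimension. It gives case (2) above and disproves Conjecture \ref{conj.weak}. The examples that it requires are built in Section \ref{section.examples}. The same rigidity yields a continuity property of the exponents, Theorem \ref{thmB}. This is what lets us hit prescribed values in Section \ref{section.main}, where the Main Theorem is proved. For $d\ge4$ we do not describe all the possible spectra.\par\vspace{.3em}

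The central step follows the method of \cite{MMRU}. A Jacobian of the conjugacy is a formal solution of a cohomological equation. Once it is identified with a Pesin--Sinai product, it is a continuous solution, and exponents of $f$ are tied to exponents of $A$. In \cite{MMRU} the identification comes from an equality of entropies. Here nothing is assumed about the entropy, and the identification comes from the equality of exponents of $f$ with each other.\par\vspace{.3em}

Other ideas are borrowed too. Combining the invariance principle with a reduction to conformal blocks is done in \cite{KS13} for fiber bunched cocycles; see \cite{Vi,Bu} for cocycles that are not bunched. Proposition \ref{prop.conformal} is close to \cite{KS03}. For partially hyperbolic maps of $\T^3$, a counterpart of Proposition \ref{prop.jacobian} is due to Gan--Shi \cite{GS}. Deducing continuity from limits of holonomy invariant measures is an argument of \cite{AV}. The sources of the constructions are given where they appear.

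\section{Preliminaries}\label{section.prelim}

\begin{lemma}\label{lemma.linear}
\begin{enumerate}
\item A nonzero subspace of $\R^d$ invariant under a power of $A$ has dense image in $\T^d$.
\item (Smyth \cite{Sm}) At most two eigenvalues of $A$ have the same modulus.
\end{enumerate}
\end{lemma}
\bp
A nonconstant monic integer factor of the characteristic polynomial of $A^k$ has constant term $\pm1$, so it has a root inside the unit circle. There is only one such root, so the polynomial is irreducible. Thus $A^k$ has no nontrivial proper invariant subtorus, which gives (1).

If (2) fails, there are eigenvalues with $\beta\bar\beta=\gamma\bar\gamma$ and $\beta\ne\gamma,\bar\gamma$. Apply a Galois automorphism that sends $\beta$ to the small eigenvalue. The right side gets modulus greater than $1$. The left side gets modulus less than $1$, because $|\det A|=1$.
\ep{Lemma \ref{lemma.linear}}

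\begin{notation}
For $f\in\An^2(A)$, we write $F^n_x=Df^n|_{E^u_x}$. The stable foliation is homeomorphic to a linear one, hence orientable, and $\varphi^t$ is the unit speed flow along it. For $y\in W^s(x)$, the map $\Theta_{x,y}:E^u_x\to E^u_y$ is the derivative of the {\bf stable holonomy}.
\end{notation}

The next lemma shows that $\Theta$ exists. Under the identification $E^u=T\T^d/E^s$, it is the action of $D\varphi^t$.

\begin{lemma}\label{lemma.C1}
The bundles $E^s$ and $E^u$ are $C^1$, and $E^s$ varies continuously in the $C^1$ topology when $f$ varies in the $C^2$ topology. The map $(x,t)\mapsto\Theta_{x,\varphi^tx}$ is locally H\"older.
\end{lemma}
\bp
Since the volume is preserved, $\|Df^n|_{E^s_x}\|$ is comparable to $|\det F^n_x|^{-1}$. Hence
\begin{equation}\label{bunching}
\|Df^n|_{E^s_x}\|\,\|F^n_x\|\,\|(F^n_x)^{-1}\|\le C\|(F^n_x)^{-1}\|^{d-1}\le Ce^{-cn}.
\end{equation}
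This is the hypothesis of the $C^1$ section theorem \cite[\S3]{HPS} for $E^s$. The hypothesis for $E^u$ holds because $\dim E^s=1$. The derivative of $E^s$ is the fixed point of a uniform contraction that depends continuously on $f$, so it depends continuously on $f$ too.

Let $I_{x,y}:E^u_x\to E^u_y$ be the projection along $E^s_y$. On local stable leaves, $\Theta_{x,y}=I_{x,y}+O(d(x,y))$. Also $\Theta_{x,y}=(F^n_y)^{-1}\Theta_{f^nx,f^ny}F^n_x$. By \eqref{bunching}, the map $(F^n_y)^{-1}I_{f^nx,f^ny}F^n_x$ approximates $\Theta_{x,y}$ with error $O(e^{-cn})$. Its Lipschitz constant is $O(e^{Cn})$, so the limit is H\"older.
\ep{Lemma \ref{lemma.C1}}

Let $h$ be the conjugacy homotopic to the identity \cite[Theorem 18.6.1]{KH}. Lift $f$ and $h$ to $\R^d$ so that $h\circ f=A\circ h$. Let $V$ be the unstable space of $A$, and let $\pi:\R^d\to V$ be the projection along the stable line. Put
$$q=\pi\circ h,\qquad \Delta=\pi(\Z^d).$$
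The stable line is dense in $\T^d$, so $k\Delta$ is dense in $V$ for every $k\ge1$.

The fibers of $q$ are the stable leaves of $f$, and $q$ maps each unstable leaf homeomorphically onto $V$. The stable holonomies are $C^1$, so all these homeomorphisms put the same $C^1$ structure on $V$.

\begin{definition}
The {\bf leaf space} $\cN$ is $V$ with this $C^1$ structure.
\end{definition}

The map $q:\R^d\to\cN$ is a $C^1$ submersion. The map $A$ and the translations by $\Delta$ are $C^1$ diffeomorphisms of $\cN$. The other translations of $V$ are, a priori, only homeomorphisms.

We use two published results. When $d=3$ and $\lambda_1(f)>\lambda_2(f)$, the corresponding Oseledets lines are called $E^{uu}$ and $E^{wu}$.

\begin{theorem}[Normal forms, Kalinin--Sadovskaya \cite{KS17}]\label{normal.forms}
Assume that
\begin{itemize}
\item[(a)] $\lambda_1(f)=\lambda_{d-1}(f)$, or
\item[(b)] $d=3$, $f$ is $C^\infty$ and $\lambda_1(f)>\lambda_2(f)$.
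\end{itemize}
On a set of full measure there is a measurable family of diffeomorphisms $\Phi_x:E^u_x\to W^u(x)$, with locally H\"older derivative, $\Phi_x(0)=x$ and $D\Phi_x(0)=\mathrm{id}$. For $x,y$ in this set and on the same unstable leaf, the following holds. In case (a), $\Phi_{fx}^{-1}f\Phi_x$ and $\Phi_y^{-1}\Phi_x$ are affine. In case (b), $\Phi_y^{-1}\Phi_x$ sends lines parallel to $E^{uu}_x$ to lines parallel to $E^{uu}_y$.
\end{theorem}

We call $q\circ\Phi_x$ a {\bf leaf chart}. It is a global $C^1$ parametrization of $\cN$ by $\R^{d-1}$.

\begin{theorem}[Invariance principle, Ledrappier \cite{Le}; see \cite{AV}]\label{ledrappier}
Let $T$ be an invertible measure preserving map of a Lebesgue probability space. Let $\mathcal F$ be a generating $\sigma$-algebra with $T^{-1}\mathcal F\subset\mathcal F$. Consider an $\mathcal F$-measurable matrix cocycle $B$ with $\log\|B^{\pm1}\|$ integrable and with all its exponents equal. Then every measurable invariant family of probability measures on projective space is $\mathcal F$-measurable mod $0$.
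\end{theorem}

\begin{definition}
An {\bf invariant family} is a measurable family of probability measures $\eta_x$ on the complete flags of $E^u_x$, with $(F_x)_*\eta_x=\eta_{fx}$ a.e. It is {\bf $s$-invariant} if, for every $t$, $(\Theta_{x,\varphi^tx})_*\eta_x=\eta_{\varphi^tx}$ a.e.
\end{definition}

Invariant families exist by the Krylov--Bogolyubov argument. By Fubini's theorem, an $s$-invariant one descends to a measurable family on $\cN$, which is invariant under $\Delta$ and $A$.

\begin{proposition}\label{prop.invariance}
If $\lambda_1(f)=\lambda_{d-1}(f)$, every invariant family is $s$-invariant, and it is a.e.\ constant in almost every leaf chart.
\end{proposition}
\bp
Complete flags embed in the projective space of $\bigotimes_j\Lambda^jE^u$, where the cocycle again has a single exponent. Fix a Markov partition. In each rectangle, trivialize $E^u$ over one unstable plaque and extend the trivialization by $\Theta$. The cocycle becomes constant on stable plaques and stays bounded. By Theorem \ref{ledrappier}, $\eta$ is $\Theta$-invariant on almost every stable plaque. The backward images of plaques exhaust almost every stable leaf, so $\eta$ is $s$-invariant.

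On almost every unstable leaf, Theorem \ref{normal.forms} gives a parallel transport that commutes with $F$. Choose a union $Y$ of unstable plaques, with $m(Y)>0$, such that the transport inside these plaques is uniformly bounded. Use it to trivialize $E^u$ over $Y$. The first return time of $f^{-1}$ to $Y$ is integrable and constant on plaques. So Theorem \ref{ledrappier} applies to the return map and to the $\sigma$-algebra of unstable plaques. Hence $\eta$ is parallel on almost every plaque of $Y$. By recurrence, the forward images of these plaques exhaust almost every unstable leaf.
\ep{Proposition \ref{prop.invariance}}

For $d=3$ a flag is a line $\R v$, with $|v|=1$. The {\bf exponent} of $\eta$ is then $\iint\log|F_xv|\,d\eta_x\,dm$.

\begin{cor}\label{cor.sstate}
If $d=3$, there is an $s$-invariant family with exponent $\lambda_2(f)$.
\end{cor}
\bp
If $\lambda_1(f)=\lambda_2(f)$, take any invariant family. Otherwise take the Dirac masses at $E^{wu}$. They are $s$-invariant because $\Theta$ preserves forward growth rates.
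\ep{Corollary \ref{cor.sstate}}

\section{Rigidity results}\label{section.rigidity}

\begin{maintheorem}[Rigidity of a multiple exponent]\label{thmA}
Let $a>0$. There is $f\in\An^2(A)$ with $\lambda_1(f)=\dots=\lambda_{d-1}(f)=a$ if and only if
\begin{equation}\label{condition.A}
\lambda_2(A)=\dots=\lambda_{d-1}(A)=a.
\end{equation}
When this happens, $d\le4$ and $f$ can be taken real analytic.
\end{maintheorem}

\begin{maintheorem}[Continuity below the linear value]\label{thmB}
For $d=3$, the function $f\mapsto\min\{\lambda_2(f),\lambda_2(A)\}$ is continuous on $\An^\infty(A)$ in the $C^2$ topology.
\end{maintheorem}

\begin{cor}
Conjecture \ref{conj.weak} is false for every $d\ge3$. No $C^2$ volume preserving Anosov diffeomorphism of $\T^d$ has spectrum $(a,\dots,a,-(d-1)a)$ if $e^a$ is transcendental, or if $d\ge5$.
\end{cor}

Indeed, the linear part of such a map would have exactly one contracting eigenvalue, and $e^a$ would be the modulus of an algebraic number.

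\subsection{Strategy}
Suppose that $E\subset E^u$ is an invariant bundle, tangent to a foliation that $h$ sends to the cosets of a subspace $V_E\subset V$. Let $\phi(x)$ be the logarithm of the Jacobian of $F_x$ on $E^u/E$. If $h$ had a Jacobian $Jh$ transverse to $E$ inside unstable leaves, then $\psi=-\log Jh$ would solve
\begin{equation}\label{cohomological}
\phi(x)-\log|\det A_{V/V_E}|=\psi(fx)-\psi(x).
\end{equation}
We show that this formal solution is a continuous function when $E$ is nonzero and flat, in the sense defined next. Then we show that equal exponents produce a flag of flat bundles, and that a discontinuity of $\lambda_2$ produces a flat line bundle.

\subsection{Flat bundles and the cohomological equation}

\begin{definition}
A subbundle of $T\cN$ is {\bf flat} if it is constant in some leaf chart, and is invariant under $k\Delta$ and $A^k$ for some $k\ge1$.
\end{definition}

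In the chart, its leaves are parallel affine subspaces. Replacing $f$ and $A$ by their $k$-th powers multiplies all exponents by $k$, so we assume in this subsection that $A$ itself preserves the bundles considered.

\begin{lemma}\label{lemma.flat}
The leaves of a flat bundle are the cosets of an $A$-invariant subspace $V_E\subset V$. Its pull-back by $Dq|_{E^u}$ is a H\"older $f$-invariant bundle $E\subset E^u$ on $\T^d$.
\end{lemma}
\bp
Lying on the same leaf is a closed relation, and $k\Delta$ is dense. So every translation of $V$ permutes the leaves. The leaf through $0$ is therefore a closed connected subgroup $V_E$, and the other leaves are its cosets. In particular the bundle is invariant under all of $\Delta$, so $E$ descends to $\T^d$. It is locally H\"older along the leaf that defines the chart, and it is $\Theta$-invariant. By Lemma \ref{lemma.C1} it is H\"older.
\ep{Lemma \ref{lemma.flat}}

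We use the same letter for a flat bundle and for its pull-back.

\begin{proposition}\label{prop.jacobian}
If $E\ne0$ is flat, then \eqref{cohomological} has a continuous solution. So the exponents of $f$ on $E^u/E$ and those of $A$ on $V/V_E$ have the same sum.
\end{proposition}
\bp
The chart gives $C^1$ coordinates on the quotient $V/V_E$ of $\cN$, and $q$ induces a $C^1$ submersion $\bar q$ of $\R^d$ onto it. Let $J(y)>0$ be the Jacobian of $D\bar q$ on $E^u_y/E_y$ in these coordinates. Since $\phi$ is H\"older, the Pesin--Sinai product
$$\rho(x,y)=\exp\sum_{n\ge1}\bigl(\phi(f^{-n}x)-\phi(f^{-n}y)\bigr),\qquad y\in W^u(x),$$
is continuous and positive.

Let $y,y'$ lie on the same unstable leaf, with $\bar q(y)=\bar q(y')$. The ratio $J(y')/J(y)$ does not depend on the coordinates, so it is unchanged by integer translations of the pair. It follows that $J(f^{-n}y')/J(f^{-n}y)\to1$. The chain rule for $\bar q\circ f=A\circ\bar q$ gives
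$$\frac{J(fy')}{J(fy)}=e^{\phi(y)-\phi(y')}\frac{J(y')}{J(y)}.$$
Hence $J(y')/J(y)=\rho(y,y')$. So for $y\in W^u(x)$, the number $\rho(x,y)/J(y)$ depends only on $x$ and $\bar q(y)$.

Take the measure on $V/V_E$ that has this density in our coordinates, and translate it by $-\bar q(x)$. Call the result $\nu_x$. It does not depend on the coordinates. It satisfies:
\begin{enumerate}
\item $x\mapsto\nu_x$ is $\Z^d$-periodic and vaguely continuous;
\item if $x'\in W^u(x)$, then $\nu_{x'}$ is proportional to the translate of $\nu_x$ by $\bar q(x)-\bar q(x')$;
\item $A_*\nu_x=e^{-\phi(x)}\nu_{fx}$.
\end{enumerate}
The last two follow from $\rho(x,y)=\rho(x,x')\rho(x',y)$ and $\rho(fx,fy)=e^{\phi(x)-\phi(y)}\rho(x,y)$.

By (2), the class of $\nu_x$ up to scale is constant on $h^{-1}(h(x)+V_E)$. This set is dense in $\T^d$ by Lemma \ref{lemma.linear}, because $V_E\neq0$. By (1), the class does not depend on $x$. Now (2) says that $\nu_x$ is proportional to all of its translates. So it is a multiple of $e^{\chi(v)}dv$, where $dv$ is Haar measure on $V/V_E$ and $\chi$ is linear. By (3), $\chi\circ A=\chi$, so $\chi=0$.

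Thus $\nu_x=e^{\psi(x)}dv$ with $\psi$ continuous on $\T^d$, and (3) is equation \eqref{cohomological}. Integrating it with respect to $m$ gives the last statement.
\ep{Proposition \ref{prop.jacobian}}

\begin{proposition}\label{prop.conformal}
Let $E'\subset E$ be flat in the same chart, with $\dim E/E'\ge2$. Suppose that $k\Delta$ preserves a conformal structure on $E/E'$ that is constant in this chart. Then the exponents of $f$ on $E/E'$ are those of $A$ on $V_E/V_{E'}$.
\end{proposition}
\bp
The chart makes each leaf of $E$, taken modulo the leaves of $E'$, into a Euclidean space. An element of $k\Delta$ maps each of these spaces onto another one by a $C^1$ conformal diffeomorphism. Such a map is a similarity, by complex analysis in dimension two and by Liouville's theorem \cite{Ge} in higher dimension. Taking locally uniform limits, the same holds for every translation of $V$.

So $V_E/V_{E'}$ acts simply transitively by similarities on each of these spaces. A similarity without fixed points is an isometry. An isometry that commutes with a transitive group of isometries has constant displacement, so it is a Euclidean translation.

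Differentiating this action at $q(x)$ gives a linear isomorphism $L_x:V_E/V_{E'}\to E_x/E'_x$, continuous in $x$. It does not depend on the chart. Hence it is $\Z^d$-periodic and satisfies $F_xL_x=L_{fx}A$.
\ep{Proposition \ref{prop.conformal}}

\subsection{Proof of the necessity in Theorem \ref{thmA}}
Take an invariant family. By Proposition \ref{prop.invariance}, it descends to $\cN$ and is a.e.\ equal to a constant $\eta_0$ in some leaf chart. Let $S\subset\GL(d-1,\R)$ be the stabilizer of $\eta_0$, which is a closed group. Let $\Gamma$ be the group generated by $\Delta$ and $A$. In the chart, $D\gamma(p)\in S$ for every $\gamma\in\Gamma$ and almost every $p$, hence for every $p$.

\begin{claim}\label{claim.amenable}
Some closed normal subgroup $S'\subset S$ of finite index preserves a flag $0=E_0\subsetneq\dots\subsetneq E_l=\R^{d-1}$ and a conformal structure on each $E_i/E_{i-1}$.
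\end{claim}
\bp
This is classical. Take a flag of maximal length among those whose stabilizer in $S$ has finite index, and let $S'$ be the normal core of this stabilizer. A complete flag of $\R^{d-1}$ induces a complete flag, hence a line, in $E_i/E_{i-1}$. So $S'$ preserves a probability measure on the projective space of this quotient.

If this measure charged a proper subspace, $S'$ would permute the finitely many subspaces of greatest mass among the charged ones of least dimension. The flag could then be lengthened. So no proper subspace is charged. By Furstenberg's lemma \cite[\S3.2]{Z}, the stabilizer of such a measure in the projective group is compact, and so it preserves a conformal structure.
\ep{Claim \ref{claim.amenable}}

Since $\cN$ is connected, the class of $D\gamma(p)$ in $S/S'$ does not depend on $p$. This defines a homomorphism from $\Gamma$ to a finite group. Its kernel contains $k\Delta$ and $A^k$ for some $k$. So the $E_i$ are flat bundles.

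If $\dim E_i/E_{i-1}\ge2$, all the exponents of $A$ on $V_{E_i}/V_{E_{i-1}}$ equal $a$, by Proposition \ref{prop.conformal}. If this dimension is $1$ and $i\ge2$, the same follows from Proposition \ref{prop.jacobian}, applied to $E_{i-1}$ and to $E_i$. So at least $d-2$ of the $d-1$ positive exponents of $A$ equal $a$. By \eqref{entropy.inequality}, the remaining one is at least $a$. This is \eqref{condition.A}. Finally, Lemma \ref{lemma.linear} gives $d-2\le2$.
\ep{Theorem \ref{thmA}, necessity}

\subsection{Proof of Theorem \ref{thmB}}
The exponent $\lambda_3(f)=\int\log\|Df|_{E^s}\|\,dm$ is continuous. The exponent $\lambda_1(f)=\inf_n\frac1n\int\log\|Df^n\|\,dm$ is upper semicontinuous. So $\lambda_2$ is lower semicontinuous. It is therefore enough to prove that
$$f_k\to f\ \text{ and }\ \lambda_2(f_k)\to\lambda>\lambda_2(f)\qquad\text{imply}\qquad\lambda_2(f)\ge\lambda_2(A).$$
In this situation $\lambda\le-\lambda_3(f)/2$, so $\lambda_1(f)>\lambda_2(f)$.

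Identify a line in $E^u$ with the plane that it spans together with $E^s$. Corollary \ref{cor.sstate} then gives a $Df_k$-invariant measure $\eta^k$ on the bundle of tangent planes of $\T^3$, which projects to $m$. Its $s$-invariance reads
\begin{equation}\label{closed.condition}
(D\varphi_k^t)_*\eta^k=\frac{d(\varphi^t_k)_*m}{dm}\,\eta^k\qquad\text{for all }t.
\end{equation}
By Lemma \ref{lemma.C1}, $\varphi^t_k\to\varphi^t$ in the $C^1$ topology, so \eqref{closed.condition} passes to a weak limit $\eta$. Thus $\eta$ is an $s$-invariant family for $f$, and its exponent is $\lambda$.

Since the two exponents are distinct, $\eta_x=c\,\delta_{E^{uu}_x}+(1-c)\,\delta_{E^{wu}_x}$ for a constant $c$. We have $c>0$ because $\lambda>\lambda_2(f)$. Both $\eta$ and $E^{wu}$ are $s$-invariant, hence so is $E^{uu}$. So $E^{uu}$ descends to a measurable line field on $\cN$, invariant under $\Delta$ and $A$. By Theorem \ref{normal.forms}, it is a.e.\ constant in almost every leaf chart. It therefore agrees a.e.\ with a flat bundle. By Proposition \ref{prop.jacobian}, $\lambda_2(f)$ is one of the positive exponents of $A$.
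\ep{Theorem \ref{thmB}}

\section{Proof of the sufficiency in Theorem \ref{thmA}}\label{section.examples}

We lower exponents by composing $A$ with global shears. A global twist construction for $d=2$ is pointed out in \cite[\S1.3]{BKR}. See \cite{HJJ} for another way of lowering the entropy.

\begin{proposition}\label{prop.lower}
Let $P\subset\R^d$ be an $A$-invariant subspace that properly contains the stable line, and let $0<\eps<\lambda_{d-1}(A)$. There is a family $f_s\in\An^\infty(A)$, $0\le s\le1$, real analytic in $(s,x)$, such that:
\begin{enumerate}
\item $f_0=A$, and $Df_s$ preserves $P$ and acts as $A$ on $\R^d/P$;
\item the exponents of $f_1$ on $P$ are at most $4\eps$;
\item $s\mapsto h_m(f_s)$ is real analytic.
\end{enumerate}
\end{proposition}
\bp
The eigenvalues of $A$ are distinct. Choose linear coordinates in which $A$ is block diagonal with conformal blocks, $e_d$ spans the stable line, and $P$ is spanned by $e_d$ and the vectors $e_i$, $i\in I$. Put $Q=x_1^2+\dots+x_{d-1}^2-x_d^2$. Call a matrix $B$ {\bf monotone} if $Q(Bv)>Q(v)$ for all $v\ne0$. This is an open condition. A diffeomorphism whose derivative is everywhere monotone is Anosov \cite{Lw}.

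Let $X=\sum_{i\in I}(\lambda_i(A)-\eps)(E_{ii}-E_{dd})$, where $E_{ii}$ are the diagonal matrix units. Then $Ae^{-X}$ is monotone and has norm $e^\eps$ on $P$. The nilpotent maps $N_i^\pm v=(v_i\mp v_d)(e_i\pm e_d)$ satisfy
$$N_i^++N_i^-=2(E_{ii}-E_{dd}),\qquad Q(e^{tN_i^\pm}v)=Q(v)+2t(v_i\mp v_d)^2.$$
By Trotter's formula, $e^X$ is approximated by products $e^{N_1}\cdots e^{N_k}$, where each $N_j$ is a positive multiple of some $N_i^\pm$ with $i\in I$. So we can write
$$A=Be^{N_1}\cdots e^{N_k},\qquad B\text{ monotone},\qquad\|B|_P\|\le e^{2\eps}.$$
Put $U_j=e^{N_{j+1}}\cdots e^{N_k}$ and $N_j'=U_j^{-1}N_jU_j$. Then
\begin{equation}\label{product}
Ae^{(t_1-1)N'_1}\cdots e^{(t_k-1)N'_k}=Be^{t_1N_1}\cdots e^{t_kN_k},
\end{equation}
and this matrix is monotone whenever all $t_j\ge0$.

Let $K\ge0$ be a Fej\'er kernel on $\R/\Z$, of order so high that
$$\sum_j\int\log\|e^{K(\theta)N_j}\|\,d\theta<\eps.$$
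This is possible because the kernels have mean $1$ and tend to $0$ in measure, while the integrands grow logarithmically in $K$. Let $\zeta$ be a periodic primitive of $K-1$. Approximate each $N'_j$ by a map $v\mapsto\ell_j(v)w_j$, where $\ell_j$ is an integer linear form and $w_j\in P\cap\ker\ell_j$. Define
$$g_{j,s}(x)=x+s\,\zeta(\ell_j(x))\,w_j,\qquad f_s=A\circ g_{1,s}\circ\dots\circ g_{k,s}.$$
These are volume preserving diffeomorphisms of $\T^d$, and (1) holds.

If the approximations are good enough, $Df_s(x)$ is uniformly as close as we like to \eqref{product} with $t_j=1-s+sK(\theta_j(x))\ge0$. Here $\theta_j=\ell_j\circ g_{j+1,s}\circ\dots\circ g_{k,s}$ is uniformly distributed on $\R/\Z$. So $f_s$ is Anosov, and $\int\log\|Df_1|_P\|\,dm\le4\eps$. This gives (2).

Item (3) is a standard consequence of analytic structural stability; see \cite{KKPW}. Fix $s_1$, and let $k_s$ conjugate $f_{s_1}$ to $f_s$. By the implicit function theorem in a H\"older space of small exponent, $k_s$ and $E^s_{f_s}\circ k_s$ are analytic in $s$ near $s_1$. So is the H\"older potential $\phi_s=\log\|Df_s|_{E^s}\|\circ k_s$. Its equilibrium state is $(k_s^{-1})_*m$, so $-h_m(f_s)$ is the derivative at $t=1$ of the pressure of $t\phi_s$. The pressure is analytic on H\"older spaces \cite{Ru}.
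\ep{Proposition \ref{prop.lower}}

Assume \eqref{condition.A}. If $\lambda_1(A)=a$, take $f=A$. Otherwise $\lambda_1(A)$ comes from a real eigenvalue. Let $P$ be spanned by its eigenline and the stable line, and take $\eps<a/4$. The $d-2$ exponents of $f_s$ on $\R^d/P$ equal $a$. The remaining positive exponent is $h_m(f_s)-(d-2)a$. It is continuous in $s$, greater than $a$ at $s=0$, and less than $a$ at $s=1$. So it equals $a$ for some $s$.
\ep{Theorem \ref{thmA}}

\begin{question}
For $d\ge4$, is every repeated exponent of $f\in\An^2(A)$ an exponent of $A$?
\end{question}

\section{Proof of the Main Theorem}\label{section.main}

Theorem \ref{thmA} settles the case $\xi_1=\xi_2$, and \eqref{entropy.inequality} is necessary. It remains to realize a list with
$$\xi_1>\xi_2\qquad\text{and}\qquad H:=\xi_1+\xi_2\le h_{top}(A).$$
Part of this range is known.

\begin{theorem}[{\cite[Theorem 1.7]{BKR}}]\label{thm.bkr}
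If $\lambda_1(A)>\lambda_2(A)$ and $\xi_1\le\lambda_1(A)$, such a list is the spectrum of some $f\in\An^\infty(A)$.
\end{theorem}

If $\xi_2\ge\lambda_2(A)$, then $\lambda_1(A)\ge\xi_1>\lambda_2(A)$ and Theorem \ref{thm.bkr} applies. So we assume
\begin{equation}\label{target}
0<\xi_2<\min\{H/2,\lambda_2(A)\}.
\end{equation}

If $H<h_{top}(A)$, apply Proposition \ref{prop.lower} with $P=\R^3$, making $h_m(f_1)<H$. By analyticity, $h_m(f_s)-H$ has an isolated zero $s_0$ at which it changes sign. If $H=h_{top}(A)$, take the constant family $f_s=A$. In both cases put $f=f_{s_0}$ and $\lambda_i=\lambda_i(f)$, so that $\lambda_1+\lambda_2=H$.

\subsection{Strategy}
We rotate the unstable planes inside many small boxes at the base of a tower. Towers and model perturbations are used in this way in \cite{Bo,BKR}. We get a family $f_{s,t}$, for $|s-s_0|\le r$ and $|t|\le1$, such that:
\begin{enumerate}
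\item $f_{s,t}$ is Anosov and has almost the same entropy as $f_s$.
\item $\lambda_2(f_{s,-1})$ is close to $H/2$. Here the rotations exchange fast and slow directions, as in the Ma\~n\'e--Bochi argument \cite{Bo}.
\item $\lambda_2(f_{s,1})$ is close to $0$. Here the rotations follow very eccentric ellipses, and their angle varies along stable leaves. Averaging over this angle prevents cancellations, in the spirit of the Herman--Avila--Bochi formula \cite{AB}.
\end{enumerate}
Theorem \ref{thmB} then gives a parameter with the exact spectrum.

\begin{notation}
The constants are chosen in this order: $\eps$ small, $n$ large, $r$ small, $\delta$ small. The constants $c,C$ and those implied in $O(\cdot)$ depend only on $f$, while $C_\eps$ depends only on $\eps$. A term $o(1)$ tends to $0$ with $\delta$, uniformly in $s$ and $t$, when $\eps,n,r$ are fixed. $R_\theta$ is the rotation by $\theta$.
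\end{notation}

\subsection{The perturbations}
Write $F_x^+=F^n_x$ and $F^-_x=F^n_{f^{-n}x}$.

\begin{claim}\label{claim.tower}
For large $n$, there is a finite union $Z$ of disjoint closed balls such that $Z,fZ,\dots,f^{2n-1}Z$ are disjoint and
\begin{equation}\label{tower}
m(Z\cap f^{2n}Z)\ge\frac{1-O(\eps)}{2n}.
\end{equation}
Moreover, there are a continuous orthonormal basis $(e,e')$ of $E^u|_Z$ and a locally constant $\alpha:Z\to[-\pi,\pi]$ such that, at every point of $Z$:
\begin{itemize}
\item[(Z1)] the singular values of $F^\pm$ are within a factor $e^{\eps n}$ of $e^{n\lambda_1}$ and $e^{n\lambda_2}$;
\item[(Z2)] $|F^+e|>\|F^+\|/10$ and $|(F^-)^*e'|>\|F^-\|/10$;
\item[(Z3)] $\|F^+R_\alpha F^-\|<e^{n(H+3\eps)}$.
\end{itemize}
\end{claim}
\bp
By Oseledets' theorem, (Z1) holds strictly on an open set $U$ with $m(U)>1-\eps$. Take a Rokhlin tower of height $2n$ whose complement has measure less than $\eps/n$. Each level $Y$ satisfies $m(f^{2n}Y\setminus Y)<\eps/n$. Choose one with $m(Y\setminus U)\le\eps/2n$.

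At a point of $U$, the conditions in (Z2) exclude only short arcs of directions, so they can both be met. For (Z3), rotate the image of the most expanded direction of $F^-$ onto the least expanded direction of $F^+$. These conditions are open. By Vitali's lemma, most of a large compact subset of $Y\cap U$ is covered by finitely many disjoint small closed balls centered in it. Let $Z$ be their union.
\ep{Claim \ref{claim.tower}}

{\bf The model.} Fill most of $(-1,1)^2$ with finitely many disjoint closed discs. Rotate each disc about its center, damping the angle near its boundary. This gives a smooth area preserving flow $\omega^\theta$, compactly supported in the square, with $D\omega^\theta=R_\theta$ on an invariant set $\Omega$ of relative area at least $1-\eps$. Let $b$ be a smooth function supported in $(-1,1)$ and equal to $1$ for $|z|\le1-\eps$. For $|\alpha|,|\beta|\le\pi$, put
$$G_{\alpha,\beta}(w,z)=\bigl(\omega^{b(z)(\alpha+\beta z)}(w),\,z\bigr),\qquad (w,z)\in[-1,1]^2\times[-1,1].$$
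These maps preserve each horizontal plane and the area on it. They and their inverses have $C^2$ norm at most $C_\eps$.\par\vspace{.3em}

{\bf The frames.} A {\bf frame} at $x$ is a volume preserving linear map $\R^3\to T_x\T^3$ that sends the horizontal plane to $E^u_x$ and the vertical axis to $E^s_x$. It is {\bf round} if it is an isometry on the horizontal plane. We use two continuous frame fields $P$:
\begin{itemize}
\item for $t\le0$, the round frames given by $(e,e')$ on $Z$;
\item for $t\ge0$, round frames on $f^nZ$, and on $Z$ the frames given by $(\kappa e,\kappa^{-1}e')$, where $\kappa=e^{n(\lambda_2-2\eps)}$.
\end{itemize}
Extend $P$, continuously in $s$, to frames $P_s$ for $f_s$.\par\vspace{.3em}

{\bf The boxes.} A {\bf box} is the image of $[-1,1]^3$ under a chart $p\mapsto x+\delta P_s(x)p$. Fill most of the domain of $P$ with finitely many disjoint small cubes on which $P$ is almost constant. Tile each cube, except near its boundary, by translates of $(1+\eps)\delta P(x_0)[-1,1]^3$, where $x_0$ is the center of the cube. Place a box at the center of each tile. For small $r$, chosen independently of $\delta$, these boxes are disjoint, and they fill a proportion $1-O(\eps)$ of the domain of $P$. Call their union $\cB$.

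In the chart of each box, let $g_{s,t}$ be $G_{|t|\alpha,0}$ if $t\le0$, and $G_{0,t\pi}$ if $t\ge0$. Let it be the identity outside $\cB$. Define
$$f_{s,t}=g_{s,t}\circ f_s.$$
This is a $C^\infty$-continuous family of volume preserving diffeomorphisms homotopic to $A$. For small $r$, the visits of an orbit to $\cB$ are at least $n$ steps apart, and its visits to $\cB\cap Z$ are at least $2n$ steps apart.

\subsection{Hyperbolicity and exponents}

\begin{claim}\label{claim.anosov}
Each $f_{s,t}$ is Anosov, and $h_m(f_{s,t})=h_m(f_s)+o(1)$. In the chart of each box, its stable bundle is spanned by a vector field $(\sigma,1)$ with $|\sigma|+\|D\sigma\|\le\eps$.
\end{claim}
\bp
Along an orbit, mark the visits to $\cB$, and add further marks so that all the gaps lie in $[n,2n)$. At a visit, use the chart of the box. At another mark, use a chart of the same form, centered at the point and built on a round frame for $f_s$.

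Between consecutive marks, $k$ steps apart, the map reads $G\circ S$. Here $S$ is $f_s^k$ in these charts, and $G$ is a model map or the identity. At the point of the orbit,
\begin{equation}\label{block}
DS=\begin{pmatrix}M&0\\0&\mu\end{pmatrix}+o(1),\qquad D^2S=o(1),\qquad|\mu|=|\det M|^{-1},
\end{equation}
where $M$ is the unstable derivative of $f_s^k$ in the two frames.

At most one of these frames is eccentric. If one is, (Z1) gives $\|M^{-1}\|\le C\kappa e^{-n(\lambda_2-\eps)}=Ce^{-\eps n}$. Otherwise $\|M^{-1}\|\le Ce^{-cn}$. So in all cases $\|M^{-1}\|\le Ce^{-\eps n}$, and $|\mu|\le\|M^{-1}\|^2$.

Up to $o(1)$, the matrix $D(G\circ S)$ preserves the horizontal plane and expands it by at least $ce^{\eps n}/C_\eps$, and its last column has norm at most $C_\eps|\mu|$. By the cone criterion, $f_{s,t}$ is Anosov. At the marks, its unstable plane is horizontal up to $o(1)$, and its stable line is spanned by $(\sigma,1)$ with $|\sigma|\le1$. So its unstable bundle is $o(1)$-close to that of $f_s$ everywhere. Since $G$ preserves horizontal area, the two unstable Jacobians are $o(1)$-close. By Pesin's formula, so are the entropies.

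Let $N$ be the supremum of $\|D\sigma\|$ over all marked points of all marked orbits. It is finite by Lemma \ref{lemma.C1}. Pulling back by $G$ gives a field $(\sigma',1)$ with $|\sigma'|\le C_\eps$ and $\|D\sigma'\|\le C_\eps(1+N)$. If $S$ were affine and block diagonal, pulling back by $S$ would give $\sigma=\mu M^{-1}(\sigma'\circ S)$. Note that $|\mu|\,\|M^{-1}\|\,\|M\|=\|M^{-1}\|^2$. So \eqref{block} yields
$$|\sigma|\le CC_\eps e^{-3\eps n}+o(1),\qquad N\le\bigl(CC_\eps e^{-2\eps n}+o(1)\bigr)(1+N).$$
For large $n$ and small $\delta$, this proves the last statement.
\ep{Claim \ref{claim.anosov}}

\begin{claim}\label{claim.minus}
$\lambda_2(f_{s,-1})\ge H/2-O(\eps)$.
\end{claim}
\bp
Write $\tilde f=f_{s,-1}$ and $Y=\tilde f^{-n}\cB$. The sets $\tilde f^jY$, $0\le j<2n$, are disjoint and have total measure $1-O(\eps)$. Outside them $\tilde f=f_s$. Hence
$$\lambda_1(\tilde f)\le\int_Y\log\|D\tilde f^{2n}|_{E^u}\|\,dm+O(\eps).$$
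The integrand is at most $Cn$. On a proportion $1-O(\eps)$ of $Y$, the orbit meets the part $\Omega\times[-1+\eps,1-\eps]$ of a box, where the unstable plane is rotated by $\alpha$. There the integrand is at most $n(H+4\eps)$, by (Z3). Thus $\lambda_1(\tilde f)\le H/2+O(\eps)$. On the other hand, $\lambda_1(\tilde f)+\lambda_2(\tilde f)\ge H-\eps$ by Claim \ref{claim.anosov}.
\ep{Claim \ref{claim.minus}}

\begin{claim}\label{claim.plus}
$\lambda_2(f_{s,1})=O(\eps)$.
\end{claim}
\bp
Write $\tilde f=f_{s,1}$, and let $\eta$ be the family that Corollary \ref{cor.sstate} gives for $\tilde f$. In each box, identify $T\T^3/E^s$ with the horizontal plane of the chart, and use its Euclidean norm. Let $\tau\ge n$ be the first return time of $\tilde f^{-1}$ to $\cB$. By Kac's formula, $\int_\cB\tau\,dm=1$ and
\begin{equation}\label{kac}
\lambda_2(\tilde f)=\int_\cB\int-\log|D\tilde f^{-\tau(y)}v|\;d\eta_y(v)\,dm(y),
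\end{equation}
where $|v|=1$. The integrand is at most $C\tau(y)$, because $\log\kappa$ and $\log C_\eps$ are $O(n)$. So it suffices to find a set of pairs $(y,v)$, of measure $(1-O(\eps))/n$, on which $\tau=n$ and the integrand is at most $4\eps n$. The integral of $\tau$ over the other pairs is then $O(\eps)$.

By \eqref{tower}, the set $\{\tau=n\}$ has measure $m(\cB\cap f_s^n\cB)=(1-O(\eps))/n$. For $y$ in this set, one of the points $y$ and $\tilde f^{-n}y$ lies in $Z$, and the other lies in $f^nZ$. By (Z2), the matrix $M$ of this passage satisfies $\|M\|\ge c\kappa\|F^\pm\|$. By (Z1),
$$\|M^{-1}\|=\frac{\|M\|}{|\det M|}\ge c\kappa\|(F^\pm)^{-1}\|\ge ce^{-3\eps n}.$$
Since $P_s$ is continuous, $M$ is the same, up to $o(1)$, for all such $y$ in one box. If moreover $y=(w,z)$ with $w\in\Omega$ and $|z|\le1-\eps$, then
$$D\tilde f^{-n}v=M^{-1}R_{-\pi z}v+o(1).$$

Now fix a box and follow the flow of $(\sigma,1)$ from the plane $z=0$. By Claim \ref{claim.anosov}, the stable curves that cross the box from bottom to top fill a proportion $1-O(\eps)$ of it, and along them the derivative of the flow is $O(\eps)$-close to the identity. The family $\eta$ is invariant under this derivative. So, up to a factor $1+O(\eps)$, the measure $d\eta_y\,dm$ on these curves is an average of the measures $dz$ on curves $z\mapsto(y(z),v(z))$ along which $v(z)$ turns by $O(\eps)$.

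On each such curve, $R_{-\pi z}v(z)$ stays within $O(\eps)$ of a vector that makes one full turn at constant speed. Hence
$$|M^{-1}R_{-\pi z}v(z)|\ge\eps\|M^{-1}\|$$
outside a set of $z$ of measure $O(\eps)$. For all the remaining pairs, the integrand in \eqref{kac} is at most $3\eps n+\log(C/\eps)\le4\eps n$.
\ep{Claim \ref{claim.plus}}

\subsection{The exact spectrum}
By Claim \ref{claim.anosov} and Theorem \ref{thmB}, the functions
$$u_1(s,t)=h_m(f_{s,t})-H,\qquad u_2(s,t)=\min\{\lambda_2(f_{s,t}),\lambda_2(A)\}-\xi_2$$
are continuous. For small $\eps$, condition \eqref{target} and Claims \ref{claim.minus} and \ref{claim.plus} give
$$u_2(s,-1)>0>u_2(s,1)\qquad\text{for all }s.$$

Suppose that $H<h_{top}(A)$. Then $h_m(f_s)-H$ has opposite signs at $s_0-r$ and $s_0+r$. Since $\delta$ is chosen after $r$, the function $u_1$ has these same signs along the two sides $s=s_0\pm r$. By the Poincar\'e--Miranda theorem, $u_1$ and $u_2$ have a common zero.

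Suppose that $H=h_{top}(A)$. Then $g_{s,t}$ preserves each unstable leaf of $A$ and the area on it, so $u_1$ vanishes identically. The intermediate value theorem gives a zero of $u_2$.

At the common zero, $\lambda_2(f_{s,t})=\xi_2$, because $\xi_2<\lambda_2(A)$. Also $\lambda_1(f_{s,t})+\lambda_2(f_{s,t})=H$. So the spectrum of $f_{s,t}$ is $(\xi_1,\xi_2,\xi_3)$.
\ep{Main Theorem}

\end{document}
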